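\documentclass[12pt]{article}
\usepackage{amsfonts}
\usepackage{amssymb}
\usepackage{amsmath}
\usepackage{amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\DeclareMathOperator{\rank}{rank}

\title{Sum-product estimates in division rings and without associativity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that the Elekes-Ruzsa inequality $|A+A|^4|AA|\geq c|A|^6/\log|A|$ holds in every division ring of characteristic zero, with an absolute constant $c$. This is sharp up to the logarithm and gives the sum-product exponent $6/5$, where only an unspecified exponent was known. We also show that the Erd\H{o}s-Szemer\'edi theorem does not need associativity. In any quasifield, or non-associative ring without zero divisors, we obtain the exponent $7/6$ in characteristic zero, and $19/18$ in characteristic $p$ when $|A|<p^{1/2}$.

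The main tool is a sharp projection theorem of Szemer\'edi-Trotter type, valid in all torsion-free abelian groups with no dependence on the rank.
\end{abstract}

\section{Introduction}

The notations $X\ll Y$, $Y\gg X$ and $X=O(Y)$ stand for $X\leq CY$ with $C$ an absolute constant. In particular $C$ never depends on the ambient group or ring. Logarithms are natural, and $\log_+t=\max\{0,\log t\}$.

Erd\H{o}s and Szemer\'edi \cite{ES} proved that there is a $\delta>0$ such that any finite set $A$ of integers satisfies
\begin{equation}\label{eq:sp}
\max\{|A+A|,|AA|\}\gg|A|^{1+\delta}.
\end{equation}
For real sets Elekes \cite{elekes} deduced $\delta=1/4$ from the Szemer\'edi-Trotter theorem \cite{ST}, and Elekes and Ruzsa \cite{ER} used the same theorem to show that a set with few sums has nearly the maximum number of products. Solymosi \cite{solymosi} reached $\delta=1/3-o(1)$. This has since been improved, see for instance \cite{cushman}, but $\delta=1-o(1)$ is false over the reals \cite{BSSZ}. Bourgain, Katz and Tao \cite{BKT} treated prime fields, and Lewko \cite{lewko} has recently extended the Szemer\'edi-Trotter theorem to all fields.

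Much less is known once commutativity or associativity is given up. Chang \cite{chang} proved (\ref{eq:sp}) in algebraic division algebras, and Basit and Lund \cite{BL} obtained $\delta>1/3$ for the quaternions. The results closest to ours are the following.
\begin{itemize}
\item Tao \cite{tao} showed that (\ref{eq:sp}) holds in every division ring of characteristic zero, for some unspecified $\delta>0$. See also \cite{KM} for structural results in general associative rings.
\item Solymosi and Tao \cite{SoT} showed that $|V+W|+|\mathcal{S}W|\geq c_{k,\epsilon}n^{5/4-\epsilon}$ for $n$-element sets $V,W\subseteq\mathbb{R}^k$ and any set $\mathcal{S}$ of $n$ matrices with invertible differences. The constant depends on the dimension $k$.
\item Pham, Tait, Timmons and Vinh \cite{PTTV} gave sum-product estimates in a quasifield of finite order $q$, which are non-trivial only for sets larger than $q^{1/2}$. They point out that earlier methods, including Tao's, rely on associativity.
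\end{itemize}

This leaves two questions. Do bounds of incidence-geometric strength hold in division rings of infinite dimension, such as the quotient ring of the Weyl algebra or a free skew field? And is (\ref{eq:sp}) true in general without associativity? We answer both in characteristic zero.

By a \textbf{left domain} we mean an abelian group $R$ with a multiplication such that
$$a(x+y)=ax+ay,\qquad ax\neq0\ \text{ if }a,x\neq0,\qquad ax\neq bx\ \text{ if }a\neq b,\ x\neq0.$$
Every ring without zero divisors, associative or not, is a left domain, and so is every left quasifield. A \textbf{nearfield} is a left domain whose non-zero elements form a group under multiplication; division rings are examples. We say that $R$ has characteristic zero if it is torsion-free, and characteristic $p$ if $pR=\{0\}$ for a prime $p$.

\begin{theorem}\label{theorem:division}
Let $R$ be a division ring or nearfield of characteristic zero. Every finite $A\subseteq R$ with $|A|\geq2$ satisfies
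$$|A+A|^4|AA|\gg\frac{|A|^6}{\log|A|}.$$
\end{theorem}

\begin{theorem}\label{theorem:zero}
Every finite subset $A$ of a left domain of characteristic zero satisfies $|A+A|^2|AA|\gg|A|^{7/2}$.
\end{theorem}

\begin{theorem}\label{theorem:p}
Every subset $A$ of a left domain of characteristic $p$ with $|A|<p^{1/2}$ satisfies $|A+A|^{14}|AA|^4\gg|A|^{19}$.
\end{theorem}

These give (\ref{eq:sp}) with $\delta=1/5-o(1)$, $1/6$ and $1/18$ respectively. We do not claim that these values of $\delta$ are optimal. The inequality in Theorem \ref{theorem:division}, however, is the one that Elekes and Ruzsa proved for the reals, and the set $\{1,\ldots,n\}$ shows that it is sharp up to the logarithm.

Theorems \ref{theorem:division} and \ref{theorem:zero} rest on the following result.

\begin{theorem}\label{theorem:projection}
Let $P$ be a finite subset of a torsion-free abelian group $G$. Let $L_1,\ldots,L_m$ be subgroups with $L_i\cap L_j=\{0\}$ for $i\neq j$, where $2\leq m\leq|P|$, and let $\pi_i:G\to G/L_i$ be the quotient maps. Then
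$$\Big(\prod_{i=1}^m|\pi_i(P)|\Big)^{1/m}\geq\frac{\sqrt{m|P|}}{2e}.$$
\end{theorem}

This is sharp up to the constant. To see this take $P=\{1,\ldots,N\}^2$ and the subgroups generated by the primitive vectors in $\{1,\ldots,M\}^2$ with $M\leq N$, so that $m\gg M^2$ and $|\pi_i(P)|\leq2MN$. The example $P=G=\mathbb{F}_q^2$ shows that torsion must be excluded.

For lines in the real plane, the existence of a projection of this size is a standard consequence of the Szemer\'edi-Trotter theorem. That route is closed to us, because the Szemer\'edi-Trotter bound for flats is false in unbounded dimension. Indeed, place the $q^2$ points of a finite affine plane at the vertices of a real simplex. The affine spans of its $q^2+q$ lines then meet pairwise in at most one point, and there are more than $q^3$ incidences. Over a division ring we do not know whether the Szemer\'edi-Trotter bound holds, but Theorem \ref{theorem:projection} does give a power saving.

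\begin{theorem}\label{theorem:incidence}
There is an absolute constant $c>0$ such that $n$ points and $n$ lines in the projective plane over any division ring of characteristic zero have $O(n^{3/2-c})$ incidences.
\end{theorem}

Theorem \ref{theorem:projection} is proved in Section \ref{section:projection}. From it we deduce Theorems \ref{theorem:division}, \ref{theorem:zero} and \ref{theorem:incidence} in Section \ref{section:zero}. Section \ref{section:p} contains the proof of Theorem \ref{theorem:p}.

\section{The projection theorem}\label{section:projection}

The plan is to prove an entropy inequality for all measures on $P$, by examining a measure for which it fails the most. Such a measure cannot have a heavy atom, since two points rarely share a coset and so deleting the atom would make the failure worse. If all atoms are light, we make the failure worse by multiplying the measure by a suitable affine function. The second step takes the place of a cell decomposition, and it loses nothing with the dimension.

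Multiplicative perturbations of an extremal distribution are familiar in information theory, see Gohari and Anantharam \cite{GA}. Tilting by linear functions in isotropic position is the basic step of Eldan's stochastic localisation \cite{eldan}. The trace computation below is the one behind heat flow proofs of Brascamp-Lieb inequalities \cite{BCCT,CLL}.

We work under more general hypotheses than Theorem \ref{theorem:projection} requires. For the rest of this section $P$ is a finite non-empty subset of a torsion-free abelian group $G$, and $L_1,\ldots,L_m$ are subgroups with the following properties, for some $\alpha,\theta>0$.
\begin{itemize}
\item[(i)] Each non-zero element of $G$ lies in at most $\theta m$ of the $L_i$.
\item[(ii)] Each finitely generated subgroup $W$ has $\sum_i\rank(L_i\cap W)\leq\alpha m\rank W$.
\end{itemize}
The non-empty intersections of $P$ with cosets of $L_i$ are called $i$-fibres, and $F_i(x)$ is the $i$-fibre containing $x$. For $\mu:P\to[0,\infty)$ and $F\subseteq P$ we put $\mu(F)=\sum_{x\in F}\mu(x)$.

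\subsection{Finding a function that varies little on fibres}

\begin{lemma}\label{theorem:variance}
Suppose that the support $Q$ of $\mu:P\to[0,\infty)$ has at least two elements. Then there is a function $u:Q\to\mathbb{R}$ such that
$$\sum_{x\in Q}\mu(x)u(x)=0,\qquad\sum_{x\in Q}\mu(x)u(x)^2=1,$$
$$\frac1m\sum_{i=1}^m\sum_{x\in Q}\mu(x)\big(u(x)-u_i(x)\big)^2\leq\alpha,$$
where $u_i(x)$ is the $\mu$-weighted mean of $u$ on $F_i(x)\cap Q$.
\end{lemma}

\begin{proof}
The subgroup $W$ generated by $Q-Q$ is finitely generated and torsion-free, so we may identify it with $\mathbb{Z}^d\subseteq\mathbb{R}^d$ for some $d\geq1$. After a translation, $Q\subseteq W$. Since $Q$ affinely spans $\mathbb{R}^d$, there is an invertible affine map $T$ of $\mathbb{R}^d$ for which
\begin{equation}\label{eq:isotropic}
\sum_{x\in Q}\mu(x)T(x)=0,\qquad\sum_{x\in Q}\mu(x)T(x)T(x)^{\top}=I.
\end{equation}

Let $V_i$ be the image under the linear part of $T$ of the real span of $L_i\cap W$. Let $E_i$ be the orthogonal projection onto $V_i$. If $x,y\in Q$ lie in the same $i$-fibre then $T(x)-T(y)\in V_i$. Hence the function $T-E_iT$ on $Q$ is constant on each $i$-fibre.

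Write $T_i(x)$ for the weighted mean of $T$ on $F_i(x)\cap Q$. The mean is the constant that minimises the squared deviation, so by (\ref{eq:isotropic})
$$\sum_{x\in Q}\mu(x)\|T(x)-T_i(x)\|^2\leq\sum_{x\in Q}\mu(x)\|E_iT(x)\|^2=\operatorname{tr}E_i=\rank(L_i\cap W).$$
By (ii) the average of this over $i$ is at most $\alpha d$. The left hand side is a sum of contributions from the $d$ coordinates of $T$, so one coordinate contributes at most $\alpha$ to the average. We take $u$ to be that coordinate. The two identities follow from (\ref{eq:isotropic}).
\end{proof}

\subsection{Bounding the entropy of fibres}

Let $\Delta$ be the compact set of functions $\mu:P\to[0,1]$ with $\mu(P)\leq1$. Put $\phi(t)=t\log t$, with $\phi(0)=0$, and define
$$\mathcal{H}(\mu)=\frac1m\sum_{i=1}^m\ \sum_{i\text{-fibres }F}\phi(\mu(F))-\sum_{x\in P}\phi(\mu(x)).$$
If $\mu$ is the law of a random variable $X$, this is the average over $i$ of the conditional entropy of $X$ given $\pi_i(X)$.

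\begin{proposition}\label{theorem:entropy}
Every $\mu\in\Delta$ satisfies
$$\mathcal{H}(\mu)\leq\sum_{x:\,\mu(x)>0}\mu(x)\left(\log(2e)+\alpha\log_+\frac{\theta}{\mu(x)}\right).$$
\end{proposition}

\begin{proof}
Fix $\beta>\alpha$ and $\gamma>\log(2e)$, and set
$$\Phi(\mu)=\mathcal{H}(\mu)-\sum_{x:\,\mu(x)>0}\mu(x)\left(\gamma+\beta\log_+\frac{\theta}{\mu(x)}\right).$$
It is enough to show that $\Phi\leq0$ on $\Delta$, since we may then let $\beta\to\alpha$ and $\gamma\to\log(2e)$. The function $\Phi$ is continuous, so it attains its maximum at some $\mu$. Suppose for a contradiction that $\Phi(\mu)>0$. Then $\mathcal{H}(\mu)>0$, so the support $Q$ of $\mu$ has at least two elements.

First suppose that $t=\mu(x)\geq\theta$ for some $x$. Let $\mu'$ be obtained from $\mu$ by changing its value at $x$ to zero, and put $w_i=\mu'(F_i(x))$. By (i), each $y\neq x$ belongs to $F_i(x)$ for at most $\theta m$ values of $i$. Therefore
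$$\frac1m\sum_{i=1}^mw_i\leq\theta\mu(P)\leq t.$$
For $w>0$ we have
$$\phi(w+t)-\phi(w)-\phi(t)=w\log\Big(1+\frac tw\Big)+t\log\Big(1+\frac wt\Big)\leq t+t\log\Big(1+\frac wt\Big),$$
and the resulting bound also holds for $w=0$. Since the logarithm is concave,
$$\mathcal{H}(\mu)-\mathcal{H}(\mu')=\frac1m\sum_{i=1}^m\big(\phi(w_i+t)-\phi(w_i)-\phi(t)\big)\leq t\log(2e).$$
It follows that $\Phi(\mu)-\Phi(\mu')\leq t\log(2e)-\gamma t<0$, which contradicts maximality.

So $0<\mu(x)<\theta$ for all $x\in Q$. Take $u$ from Lemma \ref{theorem:variance}, and define $\mu_s(x)=\mu(x)(1+su(x))$ on $Q$, with $\mu_s=0$ elsewhere. For $|s|$ small, $\mu_s$ has the same total mass as $\mu$ and its values on $Q$ lie in $(0,\theta)$. Thus $\mu_s\in\Delta$, and
$$\Phi(\mu_s)=\mathcal{H}(\mu_s)+\beta\sum_{x\in Q}\phi(\mu_s(x))-(\gamma+\beta\log\theta)\mu(P).$$
For $x\in Q$ we have $\mu_s(F_i(x))=\mu(F_i(x))(1+su_i(x))$. The second derivative of $\phi(a(1+sv))$ at $s=0$ is $av^2$, and so
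\begin{align*}
\frac{d^2}{ds^2}\Phi(\mu_s)\Big|_{s=0}&=\frac1m\sum_{i=1}^m\sum_{x\in Q}\mu(x)u_i(x)^2-(1-\beta)\sum_{x\in Q}\mu(x)u(x)^2\\
&=\beta-\frac1m\sum_{i=1}^m\sum_{x\in Q}\mu(x)\big(u(x)-u_i(x)\big)^2\\
&\geq\beta-\alpha>0.
\end{align*}
This is impossible at a maximum.
\end{proof}

\subsection{Proving Theorem \ref{theorem:projection}}

Applying Proposition \ref{theorem:entropy} to the uniform measure gives the following.

\begin{corollary}\label{theorem:bl}
Under the hypotheses (i) and (ii),
$$\Big(\prod_{i=1}^m|\pi_i(P)|\Big)^{1/m}\geq\frac{|P|}{2e\max\{1,\theta|P|\}^{\alpha}}.$$
\end{corollary}

\begin{proof}
Let $\mu(x)=1/|P|$ for all $x$. Since $\sum_{x\in P}1/|F_i(x)|=|\pi_i(P)|$, Jensen's inequality shows that
$$\mathcal{H}(\mu)=\frac1m\sum_{i=1}^m\frac1{|P|}\sum_{x\in P}\log|F_i(x)|\geq\frac1m\sum_{i=1}^m\log\frac{|P|}{|\pi_i(P)|}.$$
By Proposition \ref{theorem:entropy} the left hand side is at most $\log(2e)+\alpha\log_+(\theta|P|)$.
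\end{proof}

For comparison, the discrete Brascamp-Lieb inequality of Christ, Demmel, Knight, Scanlon and Yelick \cite{CDKSY} gives the lower bound $|P|^{1-\alpha}$ under hypothesis (ii). What is new in Corollary \ref{theorem:bl} is the gain of $\theta^{-\alpha}$.

Now let the $L_i$ be as in Theorem \ref{theorem:projection}. Then (i) holds with $\theta=1/m$. For $i\neq j$ the sum of $L_i\cap W$ and $L_j\cap W$ is direct, so their ranks add up to at most $\rank W$. Averaging over pairs gives (ii) with $\alpha=1/2$. As $\theta|P|\geq1$, the theorem follows from Corollary \ref{theorem:bl}. \qed

\section{The characteristic zero case}\label{section:zero}

If $AA$ is small then many dilates $sA$ have a large overlap with a fixed dilate $tA$. If $A+A$ is small as well, the corresponding sets $sA-tA$ are small. This much is standard, see \cite{BKT,garaev,tao}. We then regard the sets $sA-tA$ as projections of $A\times A$ and apply Theorem \ref{theorem:projection} directly. No product of three elements occurs in this argument, which is why associativity can be dropped.

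\subsection{Results from sumset calculus}

We use three standard results, all of which can be found in \cite{TV}. The sets involved are finite non-empty subsets of an abelian group, and $kA$ denotes the $k$-fold sumset.

\begin{lemma}[Ruzsa]\label{theorem:ruzsa}
We have $|X-Y||Z|\leq|X+Z||Y+Z|$.
\end{lemma}

\begin{lemma}[Pl\"unnecke-Ruzsa]\label{theorem:pl}
If $|A+A|\leq K|A|$ then $|kA-lA|\leq K^{k+l}|A|$.
\end{lemma}

\begin{lemma}[Balog-Szemer\'edi-Gowers]\label{theorem:bsg}
Let $K\geq2$ and $H\subseteq X\times Y$. Suppose that $|H|\geq N^2/K$, and that $X$, $Y$ and the partial sumset $\{x+y:(x,y)\in H\}$ each have at most $KN$ elements. Then there is $X'\subseteq X$ with
$$|X'+X'|\leq K^{O(1)}N,\qquad|H\cap(X'\times Y)|\geq K^{-O(1)}N^2.$$
\end{lemma}

The usual form of the last lemma has $|X'|\geq K^{-O(1)}N$ in place of the second conclusion. To get the form above, first discard those $x$ which occur in fewer than $N/(2K^2)$ pairs of $H$. This removes at most half of $H$.

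\subsection{Bounding the overlap of dilates}

\begin{definition}
A set $\mathcal{S}$ of homomorphisms from an abelian group $U$ to an abelian group $U'$ is \textbf{separating} if each member, and each difference of two distinct members, is injective.
\end{definition}

The left multiplications by non-zero elements of a left domain form a separating set.

\begin{lemma}\label{theorem:overlap}
Let $A,B$ be finite non-empty subsets of a torsion-free abelian group $U$. Let $t:U\to U'$ be an injective homomorphism, and let $s_1,\ldots,s_m:U\to U'$ be distinct members of a separating set, where $1\leq m\leq|B|^2$. If $|s_iA\cap tA|\geq\tau>0$ for all $i$, then
$$\tau\leq\frac{2e|A+B|^2}{|B|\sqrt m}.$$
\end{lemma}

\begin{proof}
The case $m=1$ holds because $\tau|B|\leq|A||B|\leq|A+B|^2$. For $m\geq2$ take $G=U\times U$ and $P=B\times B$, and let $L_i$ be the kernel of $(x,y)\mapsto s_ix-ty$. If $(x,y)\in L_i\cap L_j$ with $i\neq j$ then $s_ix=s_jx$, so $x=0$ and hence $y=0$. Theorem \ref{theorem:projection} therefore provides an $i$ with
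$$|s_iB-tB|=|\pi_i(P)|\geq\frac{|B|\sqrt m}{2e}.$$
On the other hand, Lemma \ref{theorem:ruzsa} with $Z=s_iA\cap tA$ gives
$$\tau|s_iB-tB|\leq|s_iB+Z||tB+Z|\leq|s_i(A+B)||t(A+B)|=|A+B|^2.\qedhere$$
\end{proof}

\subsection{Proving Theorem \ref{theorem:division}}

We may delete $0$ from $A$ at the cost of a constant factor. Let $n\geq1$ be the size of the remaining set. For $\lambda\neq0$ put
$$r(\lambda)=|\{(a,b)\in A^2:ab^{-1}=\lambda\}|,\qquad r'(\lambda)=|\{(a,b)\in A^2:b^{-1}a=\lambda\}|.$$
Note that $r(\lambda)=|\lambda A\cap A|$. List the non-zero values of $r$, with multiplicity, as $r_1\geq r_2\geq\cdots$. There are at most $n^2$ of them. Apply Lemma \ref{theorem:overlap} with $B=A$, with $t$ the identity, and with the left multiplications by the $j$ most popular ratios. This gives $r_j\leq2e|A+A|^2/(n\sqrt j)$, and hence
\begin{equation}\label{eq:energy}
\sum_\lambda r(\lambda)^2\ll\frac{|A+A|^4(1+\log n)}{n^2}.
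\end{equation}

The equations $b^{-1}a=d^{-1}c$ and $db^{-1}=ca^{-1}$ are equivalent, so $\sum r'(\lambda)^2=\sum r(\lambda)^2$. Also $ab=cd$ is equivalent to $c^{-1}a=db^{-1}$. Two applications of Cauchy-Schwarz now give
$$\frac{n^4}{|AA|}\leq|\{(a,b,c,d)\in A^4:ab=cd\}|=\sum_\lambda r'(\lambda)r(\lambda)\leq\sum_\lambda r(\lambda)^2.$$
Together with (\ref{eq:energy}) this proves the theorem. \qed

\subsection{Proving Theorem \ref{theorem:zero}}

We prove a more general statement. Write $\mathcal{S}A=\{sa:s\in\mathcal{S},a\in A\}$.

\begin{proposition}\label{theorem:maps}
Let $A,B$ be finite non-empty subsets of a torsion-free abelian group $U$, and let $\mathcal{S}$ be a separating set of homomorphisms on $U$ with $1\leq|\mathcal{S}|\leq|B|^2$. Then
$$|A+B|^2|\mathcal{S}A|\geq\frac1{4e}|A|^2|B||\mathcal{S}|^{1/2}.$$
\end{proposition}

\begin{proof}
The sets $sA$ have $|A|$ elements each and lie in $\mathcal{S}A$. By Cauchy-Schwarz, $\sum_{s,t\in\mathcal{S}}|sA\cap tA|\geq|\mathcal{S}|^2|A|^2/|\mathcal{S}A|$. So for some $t\in\mathcal{S}$,
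\begin{equation}\label{eq:popular}
\sum_{s\in\mathcal{S}}|sA\cap tA|\geq\frac{|\mathcal{S}||A|^2}{|\mathcal{S}A|}.
\end{equation}
By Lemma \ref{theorem:overlap} the $j$th largest term on the left is at most $2e|A+B|^2/(|B|\sqrt j)$. The sum is therefore at most $4e|A+B|^2|\mathcal{S}|^{1/2}/|B|$, and the result follows.
\end{proof}

To obtain Theorem \ref{theorem:zero} we may assume that $|A|\geq2$. Delete $0$ from $A$, take $B=A$, and let $\mathcal{S}$ consist of the left multiplications by elements of $A$. \qed

For invertible matrices, Proposition \ref{theorem:maps} also gives a version of the Solymosi-Tao estimate quoted in the introduction. Its exponent is $7/6$ rather than $5/4-\epsilon$, but its constant is independent of the dimension.

\subsection{Proving Theorem \ref{theorem:incidence}}

The outline follows the incidence theorem of \cite{BKT}: we find many pencils that each cover much of the point set, and then pass to a set of small doubling.

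Suppose that there are $I>0$ incidences, and put $K=\max\{2,n^{3/2}/I\}$. In this proof $X\preceq Y$ means that $X\leq K^{O(1)}Y$. It suffices to show that $n\preceq1$. We may therefore assume throughout that $n$ exceeds a large fixed power of $K$, and look for a contradiction.

Let $d(q)$ be the number of our lines through the point $q$. Two lines meet only once, so $\sum_qd(q)(d(q)-1)\leq n^2$. Hence deleting the points with $d(q)>5K\sqrt n$ removes at most $n^{3/2}/(4K)$ incidences. Next we repeatedly delete any point or line with fewer than $h=\sqrt n/(4K)$ remaining incidences, which removes at most $n^{3/2}/(2K)$ more. Since $I\geq n^{3/2}/K$, a non-empty configuration is left, and from now on we consider only its points and lines.

Choose a line $\ell$, and let $q_1,\ldots,q_m$ be the points on it, so that $m\geq h$. Let $P_i$ be the set of points off $\ell$ that are joined to $q_i$ by a line. Then $|P_i|\geq(h-1)^2$. Taking $\ell$ as the line at infinity identifies its complement with the torsion-free group $G=R^2$, where $R$ is the division ring. The other lines through $q_i$ become cosets of a subgroup $L_i$, and $G=L_i\oplus L_j$ for $i\neq j$. We have
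$$m\succeq\sqrt n,\qquad|P_i|\succeq n,\qquad|\pi_i(P_i)|\preceq\sqrt n.$$

All the $P_i$ lie in one set of size $n$. By averaging, there are $\succeq n$ points which each belong to $\succeq m$ of the $P_i$; call these popular. Averaging again over triples of distinct indices, and relabelling, we find a set $H\subseteq P_1\cap P_2\cap P_3$ of popular points with $|H|\succeq n$.

Write the elements of $H$ as $x+y$ with $x\in L_1$ and $y\in L_2$, and let $X$ and $Y$ be the sets of components that occur. Their sizes are $|\pi_2(H)|$ and $|\pi_1(H)|$, which are $\preceq\sqrt n$. The homomorphism $\pi_3$ is injective on $L_1$ and on $L_2$. So $H$ may be viewed as a subset of $\pi_3(X)\times\pi_3(Y)$, with partial sumset $\pi_3(H)$ of size $\preceq\sqrt n$. We apply Lemma \ref{theorem:bsg} to $H$, and then to the pairs that remain with the two sides exchanged. This gives $X'\subseteq X$ and $Y'\subseteq Y$ such that the set $P=X'+Y'$ satisfies
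$$|P\cap H|\succeq n,\qquad|P+P|\leq|X'+X'||Y'+Y'|\preceq n.$$

The points of $H$ are popular, so $\sum_i|P\cap P_i|\succeq mn$. Each term is at most $n$, so $|P\cap P_i|\succeq n$ for $\succeq m$ indices $i$. For such an $i$, some coset of $L_i$ meets $P$ in a set $F$ with $|F|\succeq\sqrt n$, and therefore
$$|\pi_i(P)|\leq\frac{|P+F|}{|F|}\preceq\sqrt n.$$
Choose $m'$ of these indices, with $m'\succeq\sqrt n$ and $2\leq m'\leq|P|$. Theorem \ref{theorem:projection} gives $m'|P|\preceq n$. As $|P|\succeq n$, this forces $\sqrt n\preceq1$, which is the required contradiction. \qed

\section{The positive characteristic case}\label{section:p}

Theorem \ref{theorem:projection} is not available here, and we replace Lemma \ref{theorem:overlap} by a counting argument. A left domain $R$ of characteristic $p$ is a vector space over $\mathbb{F}_p$, and left multiplications are linear. They therefore preserve the equation $v=\lambda\cdot u$, where the dot denotes multiplication by a scalar $\lambda\in\mathbb{F}_p$. We choose $\lambda$ so that this equation has few non-zero solutions in $A-A$, while each popular dilate matches one solution with another.

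Throughout, $A\subseteq R\setminus\{0\}$ has $1\leq n<p^{1/2}$ elements and $K=|A+A|/n$. Deleting $0$ affects Theorem \ref{theorem:p} only by a constant factor. For $\lambda\in\mathbb{F}_p^*$ put
$$D_\lambda=\{u\in A-A:u\neq0,\ \lambda\cdot u\in A-A\}.$$

\subsection{Bounding the number of solutions}

The next lemma is a Ruzsa-type injection in which an algebraic coincidence makes the auxiliary terms cancel, as in Jones and Roche-Newton \cite{JRN}. The step from $\lambda$ to $\lambda+1$ is familiar from prime fields \cite{BKT,garaev}.

\begin{lemma}\label{theorem:injection}
For any $Z\subseteq A$ and $\lambda\in\mathbb{F}_p^*$ we have
$$|D_\lambda|\,|Z+(\lambda+1)\cdot Z|\leq K^7n^2.$$
\end{lemma}

\begin{proof}
Fix one representation $\xi=b(\xi)+(\lambda+1)\cdot c(\xi)$, with $b(\xi),c(\xi)\in Z$, of each $\xi\in Z+(\lambda+1)\cdot Z$. For $u\in D_\lambda$ send $(\xi,u)$ to
$$(v_1,v_2)=\big(b(\xi)+c(\xi)+\lambda\cdot u,\ c(\xi)-u\big)\in(3A-A)\times(2A-A).$$
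We can recover $\xi=v_1+\lambda\cdot v_2$ and then $u=c(\xi)-v_2$, so the map is injective. By Lemma \ref{theorem:pl} its target has at most $K^7n^2$ elements.
\end{proof}

\subsection{Consequences for the overlap of dilates}

\begin{lemma}\label{theorem:overlapp}
Let $t\in A$, and let $s_1,\ldots,s_m$ be distinct elements of $A$ with $|s_iA\cap tA|\geq\tau$, where $m$ and $\tau$ are positive integers. Then $m\tau^4\leq4K^{14}n^4$.
\end{lemma}

\begin{proof}
The claim is trivial for $\tau=1$, so let $\tau\geq2$. Note that $\tau^2\leq n^2<p$. For each $i$ choose $Z_i\subseteq A$ with $|Z_i|=\tau$ and $s_iZ_i\subseteq tA$. Call $\lambda\in\mathbb{F}_p^*$ deficient if $|Z_i+\lambda\cdot Z_i|<\tau^2$ for every $i$. Since addition is commutative, $1$ is deficient.

We claim that there are a deficient $\lambda$ and an index $i$ with
\begin{equation}\label{eq:step}
|Z_i+(\lambda+1)\cdot Z_i|\geq\tau^2/2.
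\end{equation}
If some element of $\{2,\ldots,p-1\}$ is not deficient, let $\lambda+1$ be the least one. Otherwise all scalars in $\mathbb{F}_p^*$ are deficient, and for $\nu\in\{2,\ldots,p-1\}$ we count the solutions of
$$x_1+\nu\cdot x_2=x_3+\nu\cdot x_4,\qquad x_1,\ldots,x_4\in Z_1.$$
For each $\nu$ there are $\tau^2$ solutions with $x_2=x_4$. Any other solution has $x_1\neq x_3$ and determines $\nu$. So for some $\nu$ the number of solutions is at most
$$\tau^2+\frac{\tau^2(\tau-1)^2}{p-2}\leq2\tau^2.$$
By Cauchy-Schwarz, (\ref{eq:step}) holds with $i=1$ and $\lambda=\nu-1$. This proves the claim. For this $\lambda$, Lemma \ref{theorem:injection} gives $|D_\lambda|\leq2K^7n^2/\tau^2$.

Now take any $i$. As $\lambda$ is deficient, there are $x_1,\ldots,x_4\in Z_i$ with $x_1+\lambda\cdot x_2=x_3+\lambda\cdot x_4$ and $x_2\neq x_4$. Let $y_j\in A$ satisfy $ty_j=s_ix_j$. Left multiplication by $s_i$ and by $t$ is linear and injective, so $y_1+\lambda\cdot y_2=y_3+\lambda\cdot y_4$ and $y_2\neq y_4$. Thus $u=x_2-x_4$ and $w=y_2-y_4$ both lie in $D_\lambda$, and $s_iu=tw$. Since $u\neq0$, the pair $(u,w)$ determines $s_i$. Hence $m\leq|D_\lambda|^2\leq4K^{14}n^4/\tau^4$.
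\end{proof}

\subsection{Proving Theorem \ref{theorem:p}}

The proof of (\ref{eq:popular}) does not depend on the characteristic, so there is $t\in A$ with $\sum_{s\in A}|sA\cap tA|\geq n^3/|AA|$. By Lemma \ref{theorem:overlapp} the $j$th largest term of this sum is $O(K^{7/2}nj^{-1/4})$. Summing over $j\leq n$ gives
$$\frac{n^3}{|AA|}\ll K^{7/2}n^{7/4}.$$
Taking fourth powers and substituting $K=|A+A|/n$, we conclude that $|A+A|^{14}|AA|^4\gg n^{19}$. \qed

\end{document}
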